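# Crossed products of AF algebras beyond free groups: free-by-cyclic groups and AF embeddings for $\mathbb Z^2$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Groups are countable and discrete, and AF algebras are separable. For an action $\alpha$ of $G$ on a unital AF algebra $A$, let $H_\alpha\le K_0(A)$ be the subgroup generated by the elements $x-K_0(\alpha_g)(x)$. Consider the condition

$$H_\alpha\cap K_0(A)^+=\{0\}.\tag{K}$$

Rainone [Ra] proved that, for free groups $G$, the algebra $A\rtimes_rG$ is MF if and only if it is stably finite, if and only if (K) holds.

### Previous results

* For $G=\mathbb Z$, Brown [Br] showed that (K) is also equivalent to AF embeddability. Pimsner [Pi] had characterized AF embeddability of $C(X)\rtimes\mathbb Z$.
* For free groups, Kerr and Nowak [KN] treated zero-dimensional systems and minimal systems. Rainone and Schafhauser [RS] extended Rainone's theorem to AH algebras of real rank zero. Schafhauser [S1] treated minimal actions on nuclear UCT algebras.
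* For amenable groups, AF embeddability is known when there is a faithful invariant trace [Lin, S1]. Without this assumption, Voiculescu's problem of deciding when $C(X)\rtimes\mathbb Z^2$ is AF embeddable ([V2], [STW, Problem XI]) is described in the November 2026 survey [S2, §4] as unsolved "even when $X$ is the Cantor set".
* For free-by-cyclic groups, even the case $A=\mathbb C$ was, to my knowledge, known only for special classes. These include the virtually special groups [MT] and the families of Gao, Kunnawalkam Elayavalli and Mj [GKM].

### New results

A group is *free-by-cyclic* if it has a free normal subgroup, of any rank, with cyclic quotient.

**Theorem A.** *Suppose every finitely generated subgroup of $G$ is virtually free-by-cyclic. For every action of $G$ on a unital AF algebra $A$, the following are equivalent:*

1. *$A\rtimes_rG$ is MF;*
2. *$A\rtimes_rG$ is stably finite;*
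3. *condition (K) holds.*

Besides free groups, this covers all groups $F_r\rtimes\mathbb Z$, all surface groups, and all one-relator groups with torsion [KL]. Taking $A=\mathbb C$ shows that $C_r^*(G)$ is MF for every free-by-cyclic group.

**Theorem B.** *If $G$ is virtually $\mathbb Z^2$, these conditions are also equivalent to:*

4. *$A\rtimes G$ embeds in an AF algebra.*

*In particular, let $T_1,T_2$ be commuting homeomorphisms of a zero-dimensional compact metrizable space $X$. Then $C(X)\rtimes\mathbb Z^2$ is AF embeddable if and only if there are no $f_1,f_2\in C(X,\mathbb Z)$ for which*
$$f_1-f_1\circ T_1+f_2-f_2\circ T_2$$
*is nonnegative and nonzero.*

This solves the Cantor case of Voiculescu's problem. Neither theorem assumes minimality or a faithful trace. The criterion fails in the next dimension.

**Theorem C.** *Every group $G$ containing $\mathbb Z^3$ has an action on a unital AF algebra $A$ which satisfies (K), but for which $A\rtimes_rG$ is not stably finite.*

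The coefficient algebras here are always AF. I do not treat spaces of positive dimension, or the stronger property PFF of free-by-cyclic groups asked about in [GKM].

The proofs use several existing ideas:

* Spielberg's total ordering of $K_0$ [Sp];
* Kerr and Nowak's use of the Haagerup–Thorbjørnsen theorem;
* the Berg–Voiculescu method of spreading an error along a tower [V1];
* determinants of commutators, as in Katsura and Matui's work on $\mathbb Z^2$-actions [KM].

The main new steps are the surgery on Schreier graphs in Section 3 and the coherent choice of null-homotopies in Section 5.

## 2. Preliminaries

A separable C\*-algebra is MF if it embeds in some $\prod M_{k_n}/\bigoplus M_{k_n}$. A nonseparable algebra is called MF if its separable subalgebras are. The class is closed under subalgebras, matrix amplification, increasing unions, tensoring with $C(\mathbb T)$, and the construction $\prod E_n/\bigoplus E_n$ [BK, RS]. We write $B_\infty=\prod B/\bigoplus B$, and $\mathcal Q$ for the universal UHF algebra.

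We use Fell absorption in two forms. Let $(\pi,u)$ be a covariant pair.

* If $\pi$ is faithful, then $(\pi\otimes1,u\otimes\lambda)$ represents the reduced crossed product faithfully.
* If $(\pi,u)$ factors through the reduced crossed product, then so does $(\pi\otimes1,u\otimes\sigma)$, for every unitary representation $\sigma$.

The implications $(4)\Rightarrow(1)\Rightarrow(2)\Rightarrow(3)$ hold for all groups. For the last one, $H_\alpha$ vanishes in $K_0(A\rtimes_rG)$, whereas a nonzero projection over a stably finite unital algebra has nonzero class.

**Lemma 2.1** (after [Sp]). *If (K) holds, there is a unital inclusion $A\subset B$ with $B$ AF, such that $K_0(B)$ is divisible and totally ordered and $K_0(A)\to K_0(B)$ kills $H_\alpha$.*

*Proof.* By (K), nonzero positive elements have nonzero image in $\Gamma=(K_0(A)/H_\alpha)\otimes\mathbb Q$. Their images therefore generate a cone containing no line. Extend it to a total order on $\Gamma$. Then $\Gamma$ is a countable dimension group with order unit $[1]$, so it is $K_0(B)$ for a unital AF algebra $B$ [EHS]. The map $K_0(A)\to\Gamma$ lifts to a unital $*$-homomorphism. This kills no nonzero projection, so it is injective. ∎

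Fix such a $B$. We may replace it by $B\otimes\mathcal Q$ at any time. Write $A=\overline{\bigcup A_j}$ with $A_j$ increasing, unital and finite-dimensional, and put
$$D_j=A_j'\cap B,\qquad D=A'\cap B_\infty .$$
Each $D_j$ is a finite direct sum of corners of $B$, so it is AF. Averaging over $U(A_j)$ gives a conditional expectation $E_j:B\to D_j$. We record three facts.

**(P1)** Every $\alpha_g$ is implemented by a unitary of $B_\infty$. Indeed, $\alpha_g|_{A_j}$ and the inclusion $A_j\to B$ agree on $K_0$, so they are unitarily equivalent in $B$.

**(P2)** We have $D\subset(D_j)_\infty$ for each $j$. Moreover, every separable subset of $D$ lies in a subalgebra $\prod D_{j(n)}/\bigoplus D_{j(n)}\subset D$ with $j(n)\to\infty$. To see this, apply $E_{j(n)}$ coordinatewise, with $j(n)$ growing slowly.

**(P3)** Every unitary of $M_d(D)$ is $e^{ih}$ with $h=h^*\in M_d(D)$ and $\|h\|\le\pi$. Indeed, by (P2) it lifts to unitaries in finite-dimensional subalgebras of $M_d(D_{j(n)})$.

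**Lemma 2.2** (after [KN]). *Let $F\le G$ be free of finite rank. After replacing $B$ by $B\otimes\mathcal Q$, there is a covariant representation $X:F\to U(B_\infty)$ which induces an embedding $A\rtimes_rF\to B_\infty$.*

*Proof.* By (P1) and freeness, there is a covariant representation $x=(x_n):F\to U(B_\infty)$. By [HT], there are finite-dimensional unitary representations $\pi_m$ of $F$ with $\|\pi_m(b)\|\to\|\lambda(b)\|$ for all $b\in\mathbb C[F]$. This convergence also holds with matrix coefficients, and hence with coefficients in $B$. For a finite sum $b=\sum b_ff$ with $b_f\in A$, exactness of $C_r^*(F)$ and Fell absorption give
$$\limsup_n\Big\|\sum b_fx_n(f)\otimes\lambda(f)\Big\|=\Big\|\sum b_fx(f)\otimes\lambda(f)\Big\|=\|b\|_r.$$
Take $X(f)=(x_n(f)\otimes\pi_{m(n)}(f))_n$, with $m(n)$ growing sufficiently fast. ∎

## 3. Surgery on representations of free groups

In this section $G=F\rtimes_\beta\mathbb Z$, where $F$ has a finite nonempty basis $S$, and (K) holds. Put $S_j=\beta^j(S)$.

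We will pass from one covariant representation of $F$ to another in finitely many steps, the $j$-th step being small on $S_j$. The number of steps is controlled by the rank of a stabilizer, which does not depend on the basis.

Let $E=M_d(B_\infty)$, faithfully represented on a Hilbert space $\mathcal H$. All constants below are independent of $d$. For a countable set $\Omega$, let $A$ act diagonally on $\ell^2(\Omega)\otimes\mathcal H$.

A *model on $\Omega$* is a unitary representation $z$ of $F$ on this space, by row- and column-finite matrices over $E$, such that $z(f)az(f)^*=\alpha_f(a)$ for $a\in A$. Write $z(b)=\sum b_fz(f)$. The model is *tempered* if $\|z(b)\|\le\|b\|_r$ for all finite sums $b$. If $x$ is a tempered model on one point and $\sigma$ is an action of $F$ on $\Omega$, then $x\otimes\sigma$ is a tempered model on $\Omega$.

A *gauge unitary* supported on a finite set $K\subset\Omega$ is a unitary $K\times K$ matrix over $M_d(D)$, extended by the identity. Write $z\sim_{T,\varepsilon}z'$ if some gauge unitary $V$ satisfies
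$$\|Vz(f)V^*-z'(f)\|\le\varepsilon\qquad(f\in T).$$
This relation is symmetric, and errors add under composition.

**Lemma 3.1.** *Let $S'$ be a basis of $F$, let $s\in S'$, and let $R\ge1$ be an integer. Let $\mathcal T$ be the set of reduced $S'$-words of length at most $R$ whose rightmost letter is not $s$, including the empty word. Suppose a model $z$ and a finite set $K$ satisfy*
$$z(g)1_Kz(g)^*=1_{K_g}\qquad(g\in\mathcal T)$$
*for pairwise disjoint finite sets $K_g$. For a gauge unitary $w$ supported on $K$, define a model $z'$ by $z'(s)=z(s)w$ and $z'(a)=z(a)$ for $a\in S'\setminus\{s\}$.*

*Then $z\sim_{S',\pi/R}z'$, by a gauge unitary supported on $\bigcup K_g$.*

*Proof.* By (P3), $w=e^{ih}$ with $h$ supported on $K$ and $\|h\|\le\pi$. Put $h_g=z(g)hz(g)^*$. For $g\in\mathcal T$, these operators commute with $A$ and have disjoint supports. Let $\varphi(g)=1-|g|/R$ on $\mathcal T$, and $\varphi=0$ elsewhere. Put $V=\exp(-i\sum\varphi(g)h_g)$.

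If $a\in S'$ and $\varphi(ag)\ne0$, then $g\in\mathcal T$. Consequently
$$Vz(a)V^*=z(a)\exp\Big(i\sum_{g\in\mathcal T}\big(\varphi(g)-\varphi(ag)\big)h_g\Big).$$
The coefficient equals $1$ when $(a,g)=(s,e)$, and has modulus at most $1/R$ otherwise. Disjointness of the supports gives the estimate. ∎

**Cutting an edge.** Let $F$ act on $\Omega$, and let $s$ belong to a basis. Suppose $\omega$ and $o$ lie in different orbits and the orbit of $o$ is free. Replace the permutation $s$ by $s\circ(\omega\ o)$, keeping the other basis elements unchanged. We call this *cutting $(s,\omega)$ against $o$*.

In the Schreier graph, this deletes the edge $\omega\to s\omega$ and attaches one half of the tree $Fo$ to each of its endpoints. We use two cases.

* If the edge lies on a cycle, the two orbits merge. The new stabilizer of $\omega$ is a subgroup of the old one, of rank one less.
* If the orbit of $\omega$ is free, the result is two free orbits.

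**Proposition 3.2.** *For every $\varepsilon>0$ there are integers $\ell,m$, a finite characteristic quotient $\Lambda$ of $F$, and a finite subset $K$ of $\Omega=\Lambda\sqcup(F\times\{1,\dots,m\})$ with the following property.*

*For every $d$ and all tempered one-point models $x,x',y_1,\dots,y_m$, there are tempered models $z_0,\dots,z_\ell$ on $\Omega$ such that*
$$z_0=(x\otimes\lambda_\Lambda)\oplus\bigoplus_i(y_i\otimes\lambda_F),\qquad z_\ell=(x'\otimes\lambda_\Lambda)\oplus\bigoplus_i(y_i\otimes\lambda_F),$$
*and $z_j\sim_{S_j,\varepsilon}z_{j+1}$ by gauge unitaries supported on $K$. Moreover, each $z_0(s)^*z_j(s)$, for $s\in S$, is a gauge unitary supported on $K$.*

*Proof.* Choose $R\ge\pi/\varepsilon$. Choose a characteristic finite-index subgroup $N\le F$ containing no nontrivial element of $S$-length at most $2R$. As $N$ is characteristic, the same is true for every basis. Put $\Lambda=F/N$, $p=\operatorname{rank}N$ and $\ell=2p+1$. We will choose $m\ge p$ below.

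*The first $p$ steps.* Let $\sigma_0$ be the standard action on $\Omega$. Suppose $\sigma_j$ has been defined for some $j<p$, and has a single nonfree orbit, whose stabilizers have rank $p-j$ and lie in $N$. Choose an edge $(s,\omega)$ on a cycle of the Schreier graph of this orbit for the basis $S_j$. Cut it against $o=(e,j+1)$ to obtain $\sigma_{j+1}$. The rank drops by one, and all stabilizers still lie in the normal subgroup $N$. Thus $\sigma_p$ is free.

Let $\gamma$ be the diagonal unitary equal to $1$ on $\Lambda$ and to $y_i(g)x(g)^*$ at $(g,i)$. It commutes with $A$. Put
$$z_j=\gamma(x\otimes\sigma_j)\gamma^*\qquad(0\le j\le p).$$
These models are tempered, and $z_0$ has the required form. The sets $\sigma_j(g)\{\omega,o\}$ with $|g|_{S_j}\le R$ are pairwise disjoint, by the choice of $N$. Lemma 3.1 gives $z_j\sim_{S_j,\varepsilon}z_{j+1}$.

*The last $p$ steps.* Repeat this construction starting from $z_\ell$, with $x'$ in place of $x$ and the bases $S_{\ell-1},\dots,S_{p+1}$ in that order. This produces $z_\ell,\dots,z_{p+1}$.

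*The middle step.* Both $z=z_p$ and $z'=z_{p+1}$ consist of monomial matrices, and their underlying actions on $\Omega$ are free. A cut changes each group element at only finitely many points. Hence
$$z'(s)=z(s)w_s\qquad(s\in S),$$
where the $w_s$ are gauge unitaries supported on a finite set $L\subset\Lambda\sqcup(F\times\{1,\dots,p\})$ that depends only on the cuts.

Put $m=p+|S||L|$. Label the identity elements of the unused copies of $F$ as $o_{s,\omega}$, for $s\in S$ and $\omega\in L$. Let $t_s$ be the scalar permutation matrix $\prod_{\omega\in L}(\omega\ o_{s,\omega})$, and define models by
$$\tilde z(s)=z(s)t_s,\qquad \tilde z'(s)=z'(s)t_s.$$
The model $\tilde z$ is obtained from $z$ by $|S||L|$ successive cuts, through free actions. Lemma 3.1 applies to each cut with any radius $R'$. The same holds for $z'$ and $\tilde z'$.

Finally, $\tilde z'(s)=\tilde z(s)(t_sw_st_s)$, and $t_sw_st_s$ is supported on $O_s=\{o_{s,\omega}:\omega\in L\}$. Make these changes one generator at a time. In the copy of $F$ containing $o_{s,\omega}$, only the edge $(s,o_{s,\omega})$ is ever altered. A reduced word not ending in $s$, applied to $o_{s,\omega}$, never crosses that edge. So Lemma 3.1 applies to $O_s$, again with any radius $R'$.

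The total error on $S$ is at most $(2|S||L|+|S|)\pi/R'$. For $R'$ large, this gives $z_p\sim_{S_p,\varepsilon}z_{p+1}$.

All the supports in this construction are independent of $d,x,x',y_i$. Take $K$ to contain them and the supports of all the $z_0(s)^*z_j(s)$. ∎

Next we replace the infinite trees by finite quotients. Write $\|b\|_1=\sum\|b_f\|$.

**Proposition 3.3.** *Given $\varepsilon>0$ and a finite set $T\subset F$, let $\ell,m,\Lambda$ be as above. There is a finite characteristic quotient $\Lambda'$ of $F$, mapping onto $\Lambda$, with the following property.*

*For every $d$ and all tempered one-point models $x,x',y_i$, there are models $\bar z_0,\dots,\bar z_\ell$ on $\bar\Omega=\Lambda\sqcup(\Lambda'\times\{1,\dots,m\})$ such that:*

* *$\bar z_0$ and $\bar z_\ell$ are given by the formulas for $z_0$ and $z_\ell$, with $\lambda_{\Lambda'}$ in place of $\lambda_F$;*
* *$\bar z_j\sim_{S_j,\varepsilon}\bar z_{j+1}$;*
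* *$\|\bar z_j(b)\|\le\|b\|_r+\varepsilon\|b\|_1$ whenever $b$ is supported on $\beta^j(T)$.*

*Proof.* Let $\nu$ bound the $S$-lengths of the elements of $\beta^j(S\cup T)$ for $0\le j\le\ell$. Define *height* to be $0$ on $\Lambda$, and word length on the copies of $F$ or $\Lambda'$. Choose $n\ge\max(\nu,\pi\nu/\varepsilon)$ so that $K$ has height at most $n$. Choose $\Lambda'$ so that $F\to\Lambda'$ is injective on the ball of radius $10n$. This identifies the parts of $\Omega$ and $\bar\Omega$ of height at most $10n$.

Define $\bar z_0$ as stated, and put
$$\bar z_j(s)=\bar z_0(s)\cdot\big(z_0(s)^*z_j(s)\big)\qquad(s\in S).$$
The second factor is regarded as a gauge unitary on $K\subset\bar\Omega$. This gives the stated $\bar z_\ell$. For $|f|\le\nu$, applying the letters of $f$ one at a time shows:

(i) $\bar z_j(f)=z_j(f)$ on vectors supported at heights at most $8n$;

(ii) $\bar z_j(f)=\bar z_0(f)$ on vectors supported at heights greater than $2n$.

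Let $V$ be the gauge unitary for the $j$-th step of Proposition 3.2, and let $f\in S_j$. The operator $V\bar z_j(f)V^*-\bar z_{j+1}(f)$ vanishes at heights greater than $2n$. At the remaining heights it agrees with $Vz_j(f)V^*-z_{j+1}(f)$. So its norm is at most $\varepsilon$.

Let $\theta$ be the function of height which is $0$ up to $4n$, equals $\pi/2$ from $5n$ on, and is linear in between. Put $c_1=\cos\theta$ and $c_2=\sin\theta$. The operator
$$\bar z_j(f)-c_1\bar z_j(f)c_1-c_2\bar z_j(f)c_2$$
is obtained by multiplying the $(\omega',\omega)$ entry of $\bar z_j(f)$ by $1-\cos(\theta(\omega')-\theta(\omega))$. Its columns of height at most $2n$ vanish. By (ii), the remaining columns form a monomial matrix with entries of norm at most $\pi\nu/2n\le\varepsilon$.

Thus, by (i) and (ii), $\bar z_j(b)$ is within $\varepsilon\|b\|_1$ of
$$c_1z_j(b)c_1+c_2\bar z_0(b)c_2.$$
This has norm at most $\|b\|_r$, because $z_j$ and $\bar z_0$ are tempered and $c_1^2+c_2^2=1$. ∎

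## 4. Proof of Theorem A

### The case $G=F\rtimes_\beta\mathbb Z$ with $F$ of finite rank

Assume (K). Let $t$ generate $\mathbb Z$, with $tft^{-1}=\beta(f)$, and let $v\in U(B_\infty)$ implement $\alpha_t$. For a covariant representation $z$ of $F$ in a matrix algebra over $B_\infty$, put
$$(\Theta z)(f)=v^*z(\beta(f))v.$$
Then $\Theta$ is invertible and preserves covariance and temperedness. Since $v$ normalizes $D$, the relation $z\sim_{S_j,\varepsilon}z'$ implies $\Theta^jz\sim_{S,\varepsilon}\Theta^jz'$.

Fix $\varepsilon$ and $T$, and take $\ell,m,\Lambda,\Lambda'$ from Proposition 3.3. With $X$ as in Lemma 2.2, put
$$X_k=\Theta^{k\ell}X,\qquad U_k=X_k\otimes\lambda_\Lambda\otimes\lambda_{\Lambda'}.$$
The quotients are characteristic, so $\Theta^\ell U_k\cong U_{k+1}$. Here $\cong$ means conjugacy by a scalar unitary matrix.

Let $d=|\Lambda'|$ and $M=md/|\Lambda|$. Apply Proposition 3.3 with
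$$x=X_M\otimes\lambda_{\Lambda'},\qquad x'=X_{-1}\otimes\lambda_{\Lambda'}.$$
For $y_1,\dots,y_m$, group the representations $X_k\otimes\lambda_\Lambda$, $0\le k<M$, into $m$ direct sums of size $d$. Then
$$\bar z_0\cong U_0\oplus\dots\oplus U_M,\qquad \bar z_\ell\cong U_{-1}\oplus\dots\oplus U_{M-1}.$$
Hence $\Theta^\ell\bar z_\ell\cong\bar z_0$. It follows that
$$Y:=\bigoplus_{j=0}^{\ell-1}\Theta^j\bar z_j\ \sim_{S,\varepsilon}\ \bigoplus_{j=0}^{\ell-1}\Theta^j\bar z_{j+1}\ \cong\ \Theta^{-1}Y.$$
So there is a unitary $W$, implementing $\alpha_t$ on $A$, with
$$\|WY(\beta^{-1}(s))W^*-Y(s)\|\le\varepsilon\qquad(s\in S).$$
For $b$ supported on $T$, we also have
$$\|b\|_r\le\|Y(b)\|\le\|b\|_r+\varepsilon\|b\|_1.$$
The upper bound is from Proposition 3.3. The lower bound holds because $X$ is a direct summand of $Y$.

Let $\varepsilon\to0$ while $T$ exhausts $F$. We obtain an embedding $\phi$ of $A\rtimes_rF$ into an MF algebra $P=\prod M_{d_n}(B_\infty)/\bigoplus M_{d_n}(B_\infty)$, and a unitary $W\in P$ with $\operatorname{Ad}W\circ\phi=\phi\circ\operatorname{Ad}t$. By Fell absorption for $\mathbb Z$,
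$$A\rtimes_rG=(A\rtimes_rF)\rtimes\mathbb Z\hookrightarrow P\otimes C(\mathbb T).$$
Therefore $A\rtimes_rG$ is MF.

### The general case

**Lemma 4.1.** *Let $G_0\le G$ act on a unital AF algebra $A$ and satisfy (K). Then $G$ has an action satisfying (K) on a unital AF algebra $\tilde A$, such that $A\rtimes_rG_0$ embeds in $\tilde A\rtimes_rG$.*

*Proof.* Let $I\cong c_0(G/G_0,A)$ be the induced $G$-algebra, and let $\tilde A$ be its unitization. Summing over cosets gives a $G$-invariant homomorphism $K_0(I)\to K_0(A)/H_\alpha$. By (K), it kills no nonzero positive element. The coboundaries in $K_0(\tilde A)=K_0(I)\oplus\mathbb Z[1]$ are exactly those of $K_0(I)$, so $\tilde A$ satisfies (K). The summand of $I$ at the trivial coset is a $G_0$-equivariant copy of $A$, which gives the embedding. ∎

Consider the class of groups for which $(3)\Rightarrow(1)$ holds for all actions on unital AF algebras.

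* It is closed under subgroups, by Lemma 4.1.
* It is closed under finite-index overgroups, since (K) restricts to subgroups and $A\rtimes_rG$ embeds in $M_{[G:G_0]}(A\rtimes_rG_0)$.
* It is closed under increasing unions.

Linton [Lt] proved that every finitely generated free-by-$\mathbb Z$ group embeds in some $F_r\rtimes\mathbb Z$ with $r$ finite. Theorem A follows. ∎

## 5. Proof of Theorem B

By the finite-index embedding just used, we may assume $G=\mathbb Z^2$. Denote the generating automorphisms by $\alpha_1,\alpha_2$, and assume (K).

For $\eta:\mathbb N\to\mathbb N$ with $\eta(n)\to\infty$, let $\eta^*$ be the endomorphism $(b_n)\mapsto(b_{\eta(n)})$ of a sequence algebra. We use the following theorem.

**Reparametrization theorem** (Gabe [Ga, Theorem 4.3]). *Let $C$ be separable, $B$ unital, and $\Phi:C\to B_\infty$ a $*$-homomorphism. If $\eta^*\circ\Phi$ is approximately unitarily equivalent to $\Phi$ for every such $\eta$, then $\Phi$ is unitarily equivalent to a $*$-homomorphism into $B$.*

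### 5.1. Paths and determinants

Let $C$ be unital. A based loop $g$ in $U(C)$ has a Bott class in $K_0(C)$. If this class is zero, then $g\otimes1_q$ is null-homotopic in $U(M_q(C))$ for some $q$. If $C$ is AF, the Bott class gives an isomorphism $\pi_1(U(C))\cong K_0(C)$.

Let $\tilde U(C)$ be the group of unitary paths starting at $1$, under pointwise multiplication, modulo loops of class zero. Conjugation by an element of $\tilde U(C)$ agrees with conjugation by its endpoint. For $h=h^*$, write $\mathbf e(h)$ for the class of $t\mapsto e^{ith}$.

Each tracial state $\tau$ gives the de la Harpe–Skandalis homomorphism $\Delta_\tau:\tilde U(C)\to\mathbb R$ [HS]. It satisfies $\Delta_\tau(\mathbf e(h))=\tau(h)$, and it equals $2\pi\tau_*$ on loops. Put $|\gamma|=\sup_\tau|\Delta_\tau(\gamma)|$.

If the algebras $C_n$ have cancellation of projections, then $K_0(\prod C_n)\to\prod K_0(C_n)$ is injective. This gives:

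**(∗)** An equicontinuous sequence of loops of class zero in $U(C_n)$ has class zero in $K_0(\prod C_n)$.

This applies to AF algebras. It also applies to $C_n=D$, which has cancellation by (P2).

**Lemma 5.1.** *Let $C$ be a unital AF algebra and $\delta>0$.*

(a) *Every $\gamma\in\tilde U(C)$ equals $\mathbf e(h)\mathbf e(h')$ with $\|h\|\le2\pi+|\gamma|+\delta$ and $\|h'\|<\delta$.*

(b) *If $K_0(C)$ is divisible, every unitary is the endpoint of some $\gamma$ with $|\gamma|<\delta$.*

*Proof.* (a) By approximation, $\gamma=\gamma_0\mathbf e(h')$, where $\|h'\|<\delta$ and $\gamma_0$ is a path in a finite-dimensional subalgebra $C_0$. A limit of tracial states on increasing finite-dimensional subalgebras is a tracial state on $C$. So, after enlarging $C_0$, we have $|\gamma_0|<|\gamma|+\delta$ when computed in $C_0$.

In a matrix block, a class is determined by its endpoint and its determinant. Start with the principal logarithm of the endpoint. Repeatedly raise its smallest eigenvalue, or lower its largest, by $2\pi$ until the determinant is correct. The spectrum of the resulting $h$ has diameter at most $2\pi$, so $\|h\|\le2\pi+|\operatorname{tr}h|$.

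(b) Apply (a) to any path to the unitary, with $h'$ very small, and write $h=\sum\lambda_ip_i$. Multiply by a loop of class $-\sum q_i[p_i]$, with $q_i\in\mathbb Q$ close to $\lambda_i/2\pi$. ∎

Define
$$\mathcal G=\mathcal G(B)=\{\gamma\in\tilde U(D):|\gamma|=0\}.$$
This subgroup is functorial for unital $*$-homomorphisms of $D$. In particular, it is preserved by $\eta^*$ and by conjugation by unitaries normalizing $A$.

Call a bounded self-adjoint sequence $h_n\in D_{j(n)}$ *balanced* if $j(n)\to\infty$ and $\sup_{\tau\in T(D_{j(n)})}|\tau(h_n)|\to0$.

Put $O_j=\{u\in U(B):\operatorname{dist}(u,D_j)<1/4\}$. For a loop $g$ in $O_j$, the loop $E_j(g)$ is invertible. Let $[g]_j\in K_0(D_j)$ be its class. This class is invariant under homotopy in $O_j$, additive under concatenation, and compatible with the inclusions $D_{j+1}\subset D_j$.

**Lemma 5.2.**

(a) *$\mathcal G$ consists exactly of the classes $\mathbf e(h)$ with $h=(h_n)$ balanced. One can always take $\|h_n\|\le7$. Every unitary of $D$ is the endpoint of an element of $\mathcal G$.*

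(b) *Let equicontinuous loops $g_n$ in $U(B)$ represent a loop $g$ in $U(D)$. Then $g$ has class zero if and only if, for each $j$, we have $[g_n]_j=0$ for all large $n$.*

*Proof.* (a) Let $(h_n)$ be balanced. After a perturbation tending to zero, $h_n$ lies in a finite-dimensional subalgebra of $D_{j(n)}$ and is traceless in each block. Order the eigenvalues in each block so that all partial sums have modulus at most $\|h_n\|$. This writes $h_n=a_n-w_na_nw_n^*$, with $w_n$ unitary and $\|a_n\|\le\|h_n\|$. So every trace of $D$ kills $h$, and $\mathbf e(h)\in\mathcal G$.

Conversely, let $\gamma\in\mathcal G$. Write it as a finite product of exponentials. By (P2), it lifts to uniformly Lipschitz paths $\gamma_n$ in $U(D_{j(n)})$. For each fixed $j$, we have $|\gamma_n|\to0$ when computed in $D_j$. Otherwise a limit trace on $(D_j)_\infty\supset D$ would give $\gamma$ a nonzero determinant.

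Let $j(n)$ grow more slowly, so that $|\gamma_n|\to0$ when computed in $D_{j(n)}$. Lemma 5.1(a), with $\delta=1/n$, and (∗) now give $\gamma=\mathbf e(h)$ with $h$ as required.

The last assertion follows from (P2) and both parts of Lemma 5.1, since each $K_0(D_j)$ is divisible.

(b) If $g$ has class zero in $D$, it has class zero in $(D_j)_\infty$, so $[g_n]_j=0$ eventually. For the converse, choose $j(n)\to\infty$ so slowly that $\|E_{j(n)}(g_n)-g_n\|\to0$ and $[g_n]_{j(n)}=0$ eventually. Then apply (∗). ∎

### 5.2. Marked pairs

Write $[u,v]=uvu^*v^*$. A *marked pair* is a triple $(u,v,\rho)$, where $u,v\in U(B_\infty)$ implement $\alpha_1,\alpha_2$, and $\rho\in\mathcal G$ has endpoint $[u,v]$.

For $\xi,\zeta\in\mathcal G$, define
$$(\xi,\zeta)\cdot(u,v,\rho)=(\xi(1)u,\ \zeta(1)v,\ \rho'),$$
where $\rho'$ is $\rho$ followed by the path $t\mapsto[\xi(t)u,\zeta(t)v]$. In $\tilde U(D)$ this reads
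$$\rho'=\xi\,(u\zeta u^*)\,\rho\,(v\xi^{-1}v^*)\,\zeta^{-1}.\tag{5.1}$$
The formula shows that we have a well-defined action of $\mathcal G\times\mathcal G$ on marked pairs. Pairs in the same orbit are called *equivalent*.

**Lemma 5.3 (coherence).** *After enlarging $B$, keeping the properties in Lemma 2.1, there is a marked pair equivalent to all its reparametrizations.*

*Proof.* Choose $u_k,v_k\in U(B)$ such that
$$u_k^*au_k=\alpha_1^{-1}(a),\qquad v_k^*av_k=\alpha_2^{-1}(a)\qquad(a\in A_k).\tag{5.2}$$
Then $u_{k+1}u_k^*\in U(D_k)$. By Lemma 5.1(b), it is the endpoint of some $\xi_k\in\tilde U(D_k)$ with $|\xi_k|\le2^{-k}$. For $k\le l$, put $\xi_{k,l}=\xi_{l-1}\cdots\xi_k$ and $\xi_{l,k}=\xi_{k,l}^{-1}$. Define $\zeta_{k,l}$ in the same way from the $v_k$.

Represent these classes by the paths of Lemma 5.1(a), with $\delta=2^{-\min(k,l)}$. Along any sequences $k(n),l(n)\to\infty$, they define elements of $\mathcal G$, by Lemma 5.2(a).

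Put $u=(u_k)$ and $v=(v_k)$, and choose $\rho\in\mathcal G$ ending at $[u,v]$. Lift it to uniformly Lipschitz paths $\rho_k$ in $U(B)$ from $1$ to $[u_k,v_k]$. Let $L_{k,l}$ be the loop obtained by following, in order,
$$\rho_k,\qquad t\mapsto[\xi_{k,l}(t)u_k,\ \zeta_{k,l}(t)v_k],\qquad \rho_l\text{ reversed}.$$

For each $j$, choose $k_j$ so large that two things hold. First, $\rho_k$ lies in $O_j$ for $k\ge k_j$. Second, the commutator of any two unitaries satisfying (5.2) on $A_{k_j}$ lies in $O_j$; this is possible because $\alpha_1$ and $\alpha_2$ commute. For $k,l\ge k_j$, put $c^j_{k,l}=[L_{k,l}]_j$. Concatenation and homotopy invariance give
$$c^j_{k,l}+c^j_{l,m}=c^j_{k,m}.$$

For any $k(n),l(n)\to\infty$, formula (5.1) shows that the loop $(L_{k(n),l(n)})_n$ lies in $\mathcal G$. Testing it against limit traces on $(D_j)_\infty$ shows that $\sup_\tau|\tau_*(c^j_{k,l})|\to0$ as $k,l\to\infty$. We may therefore assume that the $k_j$ increase strictly, and that this supremum is less than $1/j$ for $k,l\ge k_j$.

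We now enlarge $\Gamma=K_0(B)$ so that $c$ becomes a coboundary. Let $p$ range over one minimal projection from each block of $A_j$. Then $K_0(D_j)=\bigoplus_p\Gamma_p$, where $\Gamma_p$ is the convex subgroup generated by $[p]$. The maps $K_0(D_{j+1})\to K_0(D_j)$ are given by integer matrices that depend only on $A_j\subset A_{j+1}$. As $\Gamma$ is totally ordered, the $p$-coordinate of $c^j_{k,l}$ lies between $-[p]/j$ and $[p]/j$.

Let $\Gamma^\omega$ be the algebraic ultrapower along a free ultrafilter. For $k\ge k_j$, let $e^j_k$ be the vector over $\Gamma^\omega$ represented by the sequence $(c^j_{k,l})_l$. Its coordinates satisfy the same bounds. Moreover,
$$e^j_k-e^j_l=c^j_{k,l},\qquad e^{j+1}_k\mapsto e^j_k .$$
The rational span $\Gamma'$ of $\Gamma$ and all these coordinates is countable and totally ordered, with the same order unit. Replace $B$ by a unital AF algebra containing it, such that the inclusion induces $\Gamma\subset\Gamma'$. Now $e^j_k\in K_0(D_j)$.

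For $k_j\le k<k_{j+1}$, precede $\rho_k$ by a loop in $U(D_j)$ of class $-e^j_k$, chosen by Lemma 5.1(a) with $\delta=1/j$. Its determinants have modulus at most $2\pi/j$. So the new $\rho$ still lies in $\mathcal G$. The new loops satisfy
$$[L_{k,l}]_j=-e^j_k+c^j_{k,l}+e^j_l=0\qquad(k,l\ge k_j).$$
By Lemma 5.2(b), the elements $(\xi_{n,\eta(n)})_n$ and $(\zeta_{n,\eta(n)})_n$ carry $(u,v,\rho)$ to $\eta^*(u,v,\rho)$. ∎

**Lemma 5.4 (existence).** *Every marked pair over $B$ is equivalent, over $B\otimes\mathcal Q$, to one of the form $(u',v',1)$. In particular, $u'$ and $v'$ commute.*

*Proof.* Let $(u,v,\rho)$ be given. Put $\theta=\operatorname{Ad}v$, and let $m\ge9$ be odd. By Lemma 5.2(a),
$$\rho\,\theta(\rho)\cdots\theta^{m-1}(\rho)=\mathbf e(h),\qquad\|h\|\le7.$$
All traces kill $h$, so $\kappa_i=\theta^{i-m}(\mathbf e(h/m))$ lies in $\mathcal G(B)$. Define
$$\xi_0=1,\qquad \xi_i=\kappa_i\,\theta(\xi_{i-1})\,\rho^{-1}\quad(1\le i\le m).$$
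Then $\xi_m=\mathbf e(h)\,\theta^{m-1}(\rho)^{-1}\cdots\rho^{-1}=1$, so the indices can be read modulo $m$.

Embed $M_m$ unitally in $\mathcal Q$, and put $\xi=\operatorname{diag}(\xi_i)\in\mathcal G(B\otimes\mathcal Q)$. Since $m$ is odd, the cyclic shift $i\mapsto i+1$ in $M_m$ equals $e^{ih_0}$ with $\operatorname{tr}h_0=0$. Put $\zeta=\mathbf e(h_0)$, which commutes with $u$ and $\rho$. By (5.1), the marking of $(\xi,\zeta)\cdot(u,v,\rho)$ is
$$\operatorname{diag}\big(\xi_i\,\rho\,\theta(\xi_{i-1})^{-1}\big)=\operatorname{diag}(\kappa_i).$$
This is $\mathbf e(k)$ for some $k$ with $\|k\|\le7/m$.

It remains to diagonalize over $m$. We work over $B\otimes\mathcal Q$. Write $\xi=\mathbf e(a^m)$ and $\zeta=\mathbf e(b^m)$, with balanced sequences of norm at most $7$. Fix unitary lifts $u_n,v_n$, and uniformly Lipschitz lifts $\rho_n$ ending at $[u_n,v_n]$. By Lemma 5.2(b), there is $n_m$ such that the following hold for $n\ge n_m$:

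* $a^m_n,b^m_n\in D_m$, and all tracial states of $D_m$ have modulus at most $1/m$ on them;
* the path $\rho_n$ followed by $t\mapsto[e^{ita^m_n}u_n,e^{itb^m_n}v_n]$ ends within $8/m$ of $1$;
* closing this path by the short geodesic gives a loop in $O_m$ of class zero in $K_0(D_m)$.

Choose odd $m(n)\to\infty$ with $n\ge n_{m(n)}$ eventually. The sequences $(a_n^{m(n)})$ and $(b_n^{m(n)})$ are balanced. The corresponding elements of $\mathcal G$ carry $\rho$ to a loop, which has class zero by Lemma 5.2(b). ∎

**Lemma 5.5 (uniqueness).** *Suppose $(u,v,1)$ and $(u',v',1)$ are equivalent, and let $\varepsilon>0$. There are commuting finite-order unitaries $s_1,s_2$ in some $M_N$, and a unitary $W\in M_N(D)$, such that*
$$\|W(u\otimes s_1)W^*-u'\otimes s_1\|<\varepsilon,\qquad\|W(v\otimes s_2)W^*-v'\otimes s_2\|<\varepsilon.$$

*Proof.* Let $(\xi,\zeta)$ give the equivalence. Form $\mathcal G\rtimes\mathbb Z^2$, where the generators $a,b$ act by $\operatorname{Ad}u$ and $\operatorname{Ad}v$. By (5.1), $\xi a$ and $\zeta b$ commute. Hence so do their $n$-th powers. Write these as $\mathbf e(h_n)a^n$ and $\mathbf e(k_n)b^n$, where $h_n,k_n\in D$ have norm at most $7$. Then $e^{ih_n}=u'^nu^{-n}$, $e^{ik_n}=v'^nv^{-n}$, and
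$$\mathbf e(h_n)\cdot u^n\mathbf e(k_n)u^{-n}=\mathbf e(k_n)\cdot v^n\mathbf e(h_n)v^{-n}.\tag{5.3}$$

Define $g_n:\partial[0,1]^2\to U(D)$ by
$$g_n(s,0)=e^{ish_n},\qquad g_n(s,1)=v'^ng_n(s,0)v^{-n},$$
$$g_n(0,t)=e^{itk_n},\qquad g_n(1,t)=u'^ng_n(0,t)u^{-n}.$$
These loops are uniformly Lipschitz, and they have class zero by (5.3). By (∗), for some fixed $q$ the maps $g_n\otimes1_q$ extend to an equicontinuous sequence $g_n:[0,1]^2\to U(M_q(D))$.

For $0\le i,j\le n$, put
$$W(i,j)=u'^{-i}v'^{-j}\,g_n(i/n,j/n)\,v^ju^i\in U(M_q(D)).$$
The boundary conditions make $W$ a function on $(\mathbb Z/n)^2$. For large $n$, equicontinuity gives
$$\|u'W(i+1,j)-W(i,j)u\|<\varepsilon,\qquad\|v'W(i,j+1)-W(i,j)v\|<\varepsilon.$$
Regard $W$ as a block diagonal matrix, and let $s_1,s_2$ be the two backward shifts on $\ell^2((\mathbb Z/n)^2)\otimes\mathbb C^q$. ∎

### 5.3. The embedding

By Lemmas 5.3 and 5.4, for a suitable AF algebra $B$ there is a marked pair $(u,v,1)$ equivalent to all its reparametrizations. Here we use that $\eta^*$ preserves equivalence.

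In $\mathcal Q=\bigotimes_{m\ge2}M_m$, let $x_m=\operatorname{diag}(0,\dots,m-1)$ in the $m$-th factor, and put $w=\exp(2\pi i\sum x_m/m!)$. The sum $\sum_{m\le n}x_m/m!$ takes each value $k/n!$, $0\le k<n!$, exactly once. Therefore $w$ is unitarily equivalent to $\chi w$ for every root of unity $\chi$. In particular, $w$ has spectrum $\mathbb T$.

Define
$$\Phi:A\rtimes\mathbb Z^2\to B_\infty\otimes\mathcal Q^{\otimes3}\subset(B\otimes\mathcal Q^{\otimes3})_\infty$$
to be the inclusion on $A$, and to send the two generators to
$$u\otimes w\otimes1\otimes1,\qquad v\otimes1\otimes w\otimes1.$$
By Fell absorption, $\Phi$ is injective.

Apply Lemma 5.5 to $(u,v,1)$ and $\eta^*(u,v,1)$, embedding $M_N$ unitally in the third copy of $\mathcal Q$. Simultaneous diagonalization of $s_1,s_2$ shows that the pair $(w\otimes1\otimes s_1,\ 1\otimes w\otimes s_2)$ is unitarily equivalent to $(w\otimes1\otimes1,\ 1\otimes w\otimes1)$. So some unitary commuting with $A$ conjugates $\Phi$ to within $\varepsilon$ of $\eta^*\circ\Phi$ on both generators.

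Thus $\Phi$ and $\eta^*\circ\Phi$ are approximately unitarily equivalent for every $\eta$. The reparametrization theorem gives an embedding of $A\rtimes\mathbb Z^2$ into the AF algebra $B\otimes\mathcal Q^{\otimes3}$.

The statement about $X$ follows because $K_0(C(X))=C(X,\mathbb Z)$ with the pointwise order. ∎

## 6. Proof of Theorem C

By Lemma 4.1, it suffices to treat $G=\mathbb Z^3$.

Let $e$ be the positive spectral projection of the Dirac operator on $L^2(\mathbb T^3)\otimes\mathbb C^2$. It commutes with $C(\mathbb T^3)=C^*(\mathbb Z^3)$ modulo the compact operators $\mathcal K$. By the odd index theorem [BD], the Toeplitz operator $ewe$ of a map $w:\mathbb T^3\to U(n)$ has index $\pm\int_{\mathbb T^3}\operatorname{ch}_3(w)$, where $\operatorname{ch}_3$ is the degree-three part of the odd Chern character. This index is $0$ when $n=1$. It is $\pm1$ for a degree-one map $w:\mathbb T^3\to SU(2)$.

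Put $A=\mathcal K+\mathbb Ce+\mathbb C1$. This is a unital AF algebra, and $\mathbb Z^3$ acts on it by conjugation by the characters $u_g\in C(\mathbb T^3)$. The group $K_0(A)$ is generated by $[1]$, $[e]$ and the class $[q]$ of a rank-one projection. Since
$$[u_geu_g^*]-[e]=\pm\operatorname{ind}(eu_ge)\,[q]=0,$$
the action on $K_0(A)$ is trivial. So (K) holds.

The crossed product contains the ideal $\mathcal K\rtimes\mathbb Z^3\cong\mathcal K\otimes C(\mathbb T^3)$. Regard a degree-one map $w$ as a unitary in $M_2(C^*(\mathbb Z^3))\subset M_2(A\rtimes\mathbb Z^3)$. Then $ewe+1-e$ is invertible modulo this ideal. Its index class $x\in K_0(C(\mathbb T^3))$ has rank $\pm1$, as one sees by evaluating at the trivial character. By exactness of the six-term sequence, $x$ vanishes in $K_0(A\rtimes\mathbb Z^3)$.

Every $K$-class of rank $2$ on a three-dimensional complex is the class of a vector bundle. Hence one of $\pm2x$ is the class of a nonzero projection in the ideal. This projection has class zero in $K_0(A\rtimes\mathbb Z^3)$, so the crossed product is not stably finite. ∎
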